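\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ave}[1]{\langle #1\rangle}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\title{Twisted paraproducts in the full range of exponents}
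\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the twisted paraproduct of Demeter and Thiele maps $L^{p_1}\times L^{p_2}$ to $L^r$ for all H\"older exponents with $1<p_1,p_2<\infty$. This settles the range $r\ge2$, which was left open by Kova\v c. The result holds for twisted singular integrals of every degree of linearity, for anisotropic dilations, and for the pointwise $\varrho$-variation of the truncations with $\varrho>2$. The range of Lebesgue exponents is optimal. The proof freezes the dual function and treats it as an operator-valued coefficient, measured in the operator norm instead of a Schatten norm. As an application, we obtain the almost everywhere convergence of ergodic--martingale paraproducts, answering a question of Kova\v c and Stip\v ci\'c.
\end{abstract}

\maketitle

\section{Introduction}
The twisted paraproduct is the bilinear singular integral
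\begin{equation}\label{eq:TP}
T(f_1,f_2)(x,y)=\operatorname{p.v.}\int_{\R^2}K(s,t)f_1(x-s,y)f_2(x,y-t)\ud s\ud t,
\end{equation}
where $K$ is a Calder\'on--Zygmund convolution kernel. Each function is averaged in one variable only, so the pieces of $T$ at different scales have no evident orthogonality. Demeter and Thiele \cite{DT} isolated this operator as the case of the two-dimensional bilinear Hilbert transform that their time-frequency analysis did not reach.

Kova\v c \cite{Kov} proved the first bounds for \eqref{eq:TP}. Combined with the fiberwise Calder\'on--Zygmund decomposition of Bernicot \cite{Ber}, they give
\[
T\colon L^{p_1}\times L^{p_2}\to L^r,\qquad 1<p_1,p_2<\infty,\quad \frac1r=\frac1{p_1}+\frac1{p_2}>\frac12 .
\]
He also gave counterexamples with one exponent equal to $\infty$, and left the range $2\le r<\infty$ undecided. The restriction $r<2$ reappears in the anisotropic version proved by Christ, Durcik and Roos \cite{CDR} for their study of the triangular Hilbert transform along a parabola. See Bernicot--Durcik \cite{BD} for bi-parameter variants, and Kova\v c--\v Skreb \cite{KSk} for martingale variants and non-adapted stochastic integrals.

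We study the $n$-linear version of \eqref{eq:TP}. Let $n\ge2$ and $\R^d=\R^{d_1}\times\dots\times\R^{d_n}$. Fix $\lambda_1,\dots,\lambda_n\ge1$ and put $D_t\xi=(t^{\lambda_1}\xi_1,\dots,t^{\lambda_n}\xi_n)$. By a \emph{symbol} we mean a function $m\in C^\infty(\R^d\setminus\{0\})$ such that each derivative of $m\circ D_t$ is bounded on $\{1/2\le|\xi|\le2\}$, uniformly in $t>0$. For Schwartz functions $f_j$ on $\R^d$ define
\[
T_m(f_1,\dots,f_n)(x)=\int_{\R^{dn}}m(\xi^1_1,\dots,\xi^n_n)\prod_{j=1}^n\widehat f_j(\xi^j)e^{2\pi ix\cdot\xi^j}\ud\xi^1\cdots\ud\xi^n,
\]
where $\xi^j_j\in\R^{d_j}$ is the $j$th block of $\xi^j\in\R^d$. For closely related averages of simplex Hilbert transforms, Durcik and Roos \cite{DR} proved bounds in a limited range when $n=2,3$, and a conditional result for all $n$. See also the estimates of Durcik, Slav\'ikov\'a and Thiele \cite{DST} for forms with cubical structure. To our knowledge, no estimate with $r\ge2$ was known for general symbols, for any $n$.

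\subsection{Main results}
Our first theorem is a Coifman--Meyer theorem for twisted multipliers.

\begin{thm}\label{thm:main}
Let $1<p_1,\dots,p_n<\infty$ and $1/r=\sum_j1/p_j$. For every symbol $m$ we have
\[
\|T_m(f_1,\dots,f_n)\|_{L^r(\R^d)}\lesssim\prod_{j=1}^n\|f_j\|_{L^{p_j}(\R^d)}.
\]
\end{thm}

No $p_j$ can be taken equal to $1$ or $\infty$, see Remark \ref{rem:sharp}. Theorem \ref{thm:main} follows from a stronger estimate for the truncations. For a family $\Xi=(\Xi_{s,t})_{s<t}$ indexed by pairs of integers, set
\begin{equation}\label{eq:var}
V^\rho(\Xi)=\sup_{k_0<\dots<k_L}\Big(\sum_{i=1}^L|\Xi_{k_{i-1},k_i}|^\rho\Big)^{1/\rho}.
\end{equation}
Let $\iota_j\colon\R^{d_j}\to\R^d$ be the inclusion of the $j$th factor.

\begin{thm}\label{thm:var}
Let $(K_k)_{k\in\Z}$ be a bounded family in the Schwartz space of $\R^d$ with $\int K_k=0$, and put
\[
T_{s,t}(x)=\sum_{s\le k<t}\int_{\R^d}K_k(z)\prod_{j=1}^nf_j(x-2^{-\lambda_jk}\iota_jz_j)\ud z .
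\]
If $\varrho>2$ and the exponents are as in Theorem \ref{thm:main}, then
\[
\|V^\varrho(T)\|_{L^r(\R^d)}\lesssim\prod_{j=1}^n\|f_j\|_{L^{p_j}(\R^d)}.
\]
\end{thm}

All degrees of linearity are deduced from one bilinear martingale inequality. Let $X$ and $Y$ be probability spaces with filtrations $(\calI_k)_{k\ge0}$ and $(\calJ_k)_{k\ge0}$. On $X\times Y$, let $E^1_k$ be the conditional expectation in $x$ with respect to $\calI_k$, the variable $y$ being frozen. Define $E^2_k$ in the same way using $y$ and $\calJ_k$. Write
\[
F_k=E^1_kF,\qquad G_k=E^2_kG,\qquad \Pi_{s,t}(F,G)=\sum_{s\le k<t}(F_k-F_s)(G_{k+1}-G_k).
\]
The integrand $F_k$ is in general not adapted to the filtration of the integrator $G_k$.

\begin{thm}\label{thm:mart}
Let $1<p,q<\infty$, $1/r=1/p+1/q$ and $\rho>1$. Then
\[
\|V^\rho(\Pi(F,G))\|_{L^r(X\times Y)}\lesssim_{p,q,\rho}\|F\|_{L^p(X\times Y)}\|G\|_{L^q(X\times Y)}.
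\]
\end{thm}

For ordinary paraproducts, variational estimates of this kind are due to Do--Muscalu--Thiele \cite{DMT} and Kova\v c--Zorin-Kranich \cite{KZ}.

\subsection{Tools and techniques}
Our point of view resembles that of the multilinear operator-valued theory of Di Plinio, Li, Martikainen and Vuorinen \cite{DLMV}. Once one argument is frozen, a family of trilinear forms is a family of operators, and it should be measured as such. For the dyadic twisted paraproduct, freezing the dual function $H$ gives
\[
\int H\sum_kF_k(G_{k+1}-G_k)=\sum_{Q=I\times J}\big\langle B_Q\ave{F}_I,\ave{G,h_J}\big\rangle_{L^2(I)} .
\]
Here $Q$ runs over dyadic squares, $h_J$ is the Haar function, and $B_Q$ is the integral operator with kernel $H(x,y)h_J(y)$ on $Q$. The average $\ave F_I$ is a function of $y$, and $\ave{G,h_J}$ is a function of $x$. Thus the form has the shape of an operator-valued paraproduct. We follow a scheme, also used for such operators in \cite[Section 5]{DLMV}, which goes back to H\"anninen--Hyt\"onen \cite{HH}: test on bounded functions, stop, and sum over a sparse family. The theorems of \cite{DLMV} do not apply directly, because our averages and differences act in different variables.

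The new ingredient is the Carleson-type estimate of Proposition \ref{prop:key}. The argument of \cite{Kov} controls $H|_Q$ by its box norm, which is a Schatten $4$-norm, and then by its Hilbert--Schmidt norm. This is why it needs $r<2$. We instead divide a positive $H$ by its marginals. The resulting operators are contractions, however concentrated $H$ may be. A variational principle controls their resolvents; it is related to triangular factorization along a chain of projections \cite{GK}. A finite difference in the spectral parameter then removes the resolvent. Kova\v c's box norm telescoping is still needed, but only for a remainder that carries an arbitrarily high power of a small parameter.

To pass from two functions to $n$ functions we use the sewing argument of rough path theory \cite{You,Lyo,Gub}. To pass from martingales to convolutions we use the square function of Jones, Seeger and Wright \cite{JSW}, as was done in \cite{Kov}.

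\subsection{Applications to ergodic theory}
Kova\v c and Stip\v ci\'c \cite{KSt} introduced a paraproduct of ergodic averages and backward martingales. They proved its convergence in a range of $L^r$ norms and asked whether it converges almost everywhere. In Section \ref{sec:erg} we show that it does, for $f\in L^p$ and $g\in L^q$ with any $p,q>1$. We also transfer Theorem \ref{thm:var} to $n$ commuting flows.

\section{Definitions and preliminaries}
\subsection{Variation and martingales}
We write $A\lesssim B$ if $A\le CB$ with a constant independent of the functions and of the number of scales. The average of $f$ over $Q$ is $\ave f_Q$.

For a sequence $(x_k)$, the notation $V^\rho(x_k)$ refers to the family $x_t-x_s$. We write $V^\rho(\Xi;[s,t])$ if the points in \eqref{eq:var} are restricted to $[s,t]$. The $\rho$th power of this quantity is superadditive in the interval. By monotone convergence, it is enough to prove our estimates on finite intervals of indices.

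The inequalities of Doob, Burkholder (see \cite{HNVW}) and L\'epingle \cite{Lep} state that a martingale $f_k=\E(f|\mathcal F_k)$ satisfies
\begin{equation}\label{eq:DBL}
\big\|\sup_k|f_k|\big\|_p+\big\|\|f_{k+1}-f_k\|_{\ell^2_k}\big\|_p+\|V^\varrho(f_k)\|_p\lesssim_{p,\varrho}\|f\|_p
\end{equation}
for $1<p<\infty$ and $\varrho>2$.

\subsection{Dyadic pairs}
Let $\Sigma^i_k$ be the $\sigma$-algebra on $X\times Y$ that corresponds to $E^i_k$, and put $\Delta^i_k=E^i_{k+1}-E^i_k$.

\begin{defn}
Filtrations $(\calI_k)_{k=0}^N$ and $(\calJ_k)_{k=0}^N$ on $X=Y=[0,1)$ form a \emph{dyadic pair} if both start from the trivial $\sigma$-algebra and if, at each step, each of them either stays the same or bisects all its atoms. A \emph{cell of level $k$} is a product $I\times J$ of atoms of $\calI_k$ and $\calJ_k$.
\end{defn}

After rescaling, the restrictions of the later levels to a cell again form a dyadic pair. For a dyadic pair and $i=1,2$,
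\begin{equation}\label{eq:reg}
E^i_{k+1}w\le2E^i_kw\ \text{ if }w\ge0,\qquad\text{and}\qquad |\Delta^i_kf|\text{ is $\Sigma^i_k$-measurable}.
\end{equation}

The next reduction is a standard martingale embedding followed by an interlacing of the two filtrations.

\begin{lem}\label{lem:red}
It suffices to prove Theorem \ref{thm:mart} for dyadic pairs and real functions.
\end{lem}

\begin{proof}
Restrict to $k\le N$. We may assume that $F,G$ are real and, after adding an initial level, that $\calI_0,\calJ_0$ are trivial. For fixed $N$ both sides of the inequality are continuous on $L^p\times L^q$. Hence we may take $F$ and $G$ to be finite sums of tensor products of simple functions.

Let $\varphi$ be one of the factors on $X$. Approximate each $\E(\varphi|\calI_k)$ uniformly within $\eps$ by a simple $\calI_k$-measurable function. Let $\calI'_k\subset\calI_k$ be generated by all these approximants with index at most $k$. Then $|\E(\varphi|\calI_k')-\E(\varphi|\calI_k)|\le2\eps$. Doing the same on $Y$ and letting $\eps\to0$, we reduce to finite spaces whose points have positive mass. Let $\calI_{N+1}$ and $\calJ_{N+1}$ consist of all subsets. By continuity, we may assume that all transition probabilities from an atom to its children are multiples of $2^{-b}$, for some integer $b$.

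Define $\pi\colon[0,1)\to X$ by letting each successive block of $b$ binary digits select a child of the current atom, with the correct probabilities. This map preserves measure. The average of $\varphi\circ\pi$ over dyadic intervals of length $2^{-bk}$ is $\E(\varphi|\calI_k)\circ\pi$. So we may assume that $\calI_k$ and $\calJ_k$ are both generated by these intervals.

Finally, replace each step by $2b$ steps: first bisect $b$ times in $y$, and then $b$ times in $x$. This gives a dyadic pair. The martingale of $F$ is constant while that of $G$ moves, so the new $\Pi_{2bs,2bt}$ equals the old $\Pi_{s,t}$.
\end{proof}

\subsection{Square functions}
For $\psi$ on $\R^e$ put $\psi_{[l]}=2^{el}\psi(2^l\cdot)$. Let $1<p<\infty$. If $\psi^l$, $l\in\Z$, are Schwartz functions with integral zero, classical Calder\'on--Zygmund theory gives
\begin{equation}\label{eq:LP}
\big\|\|\psi^l_{[l]}*f\|_{\ell^2_l}\big\|_p+\sup_N\Big\|\sum_{|l|\le N}\psi^l_{[l]}*f\Big\|_p\lesssim\sup_l[\psi^l]\,\|f\|_p,
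\end{equation}
where $[\cdot]$ is a fixed Schwartz seminorm. Let $\E_l$ denote averaging over the dyadic cubes of side $2^{-l}$. If $\varphi\in C_c^\infty(\R^e)$ has integral one, then by \cite{JSW}
\begin{equation}\label{eq:JSW}
\big\|\|\varphi_{[l]}*f-\E_lf\|_{\ell^2_l}\big\|_p\lesssim\|f\|_p .
\end{equation}

\section{An operator-valued Carleson estimate}\label{sec:key}
Fix a dyadic pair. In this section all functions are real, integrals are over $[0,1)^2$, and sums in $k$ are over $0\le k<N$.

Let $0<\delta\le1$ and let $w_0,\dots,w_N$ be measurable functions with $\delta\le w_k\le2$. They need not be adapted to either filtration. Let $a_k$ and $b_k$ be $\Sigma^1_k$-measurable functions such that
\begin{equation}\label{eq:ab}
|a_k|\le1,\qquad|a_{k+1}-a_k|\le b_k,\qquad|E^1_k(a_{k+1}-a_k)|\le b_k^2 .
\end{equation}
Set
\[
A=\int\Big(w_0+\sum_k|w_{k+1}-w_k|+\sum_kw_kb_k^2\Big),\qquad\Lambda=\log(4/\delta).
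\]
Note that $\delta\le\int w_k\le A$ for all $k$. On sequences $z=(z_k)$ of bounded functions, consider the seminorm
\[
\|z\|_*=\Big(\sum_k\int\frac{|\Delta^2_k(w_kz_k)|^2}{E^2_kw_k}\Big)^{1/2}.
\]

\begin{prop}\label{prop:key}
For every $\eps>0$ we have $\|a\|_*\lesssim_\eps\delta^{-\eps}A^{1/2}$.
\end{prop}

We use the operators
\[
P_kz=\frac{E^1_k(w_kz)}{E^1_kw_k},\qquad Q_kz=\frac{E^2_k(w_kz)}{E^2_kw_k},\qquad Q_k^+z=\frac{E^2_{k+1}(w_kz)}{E^2_{k+1}w_k}.
\]
They are conditional expectations for the measure $w_k\ud x\ud y$. In particular, they are orthogonal projections in $L^2(w_k)$ and contractions on $L^\infty$, and the range of $Q_k^+$ contains that of $Q_k$. In general $P_k$ and $Q_k$ do not commute.

\subsection{The marginals}
\begin{lem}\label{lem:ent}
For $i=1,2$ we have
\[
\sum_k\int\frac{|\Delta^i_kw_k|^2}{E^i_kw_k}\lesssim\Lambda A .
\]
\end{lem}

\begin{proof}
On $[\delta,2]$ the function $\phi(t)=t\log(t/\delta)$ satisfies $0\le\phi(t)\le\Lambda t$, $|\phi'|\lesssim\Lambda$ and $\phi''(t)=1/t$. Apply Taylor's formula at $E_k^iw_k$ and use \eqref{eq:reg}. The linear term has integral zero, so
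\begin{align*}
\frac14\int\frac{|\Delta^i_kw_k|^2}{E^i_kw_k}
&\le\int\phi(E^i_{k+1}w_k)-\int\phi(E^i_kw_k)\\
&\le\int\phi(E^i_{k+1}w_{k+1})-\int\phi(E^i_kw_k)+C\Lambda\int|w_{k+1}-w_k| .
\end{align*}
Now sum over $k$.
\end{proof}

\subsection{The resolvents}
\begin{lem}\label{lem:res}
Let $0<\tau\le1/2$ and $u^\tau_k=(1-\tau P_kQ_k)^{-1}a_k$. Then $\|u^\tau\|_*^2\lesssim\tau^{-1}\Lambda A$.
\end{lem}

\begin{proof}
Write $u_k=u_k^\tau$. The Neumann series shows that $u_k$ is $\Sigma^1_k$-measurable and that $|u_k|\le2$. For $u\in L^2(\Sigma^1_k)$ and $v\in L^2$ define
\[
\calE_k(u,v)=\int w_k\big(u^2-2a_ku+\tau(v^2-2uv)\big).
\]
Let $e_k$ be the minimum of $\calE_k$ over $L^2(\Sigma^1_k)\times L^2(\Sigma^2_k)$. For fixed $u$ the best choice is $v=Q_ku$, and it gives the value
\[
\|u\|_{L^2(w_k)}^2-\tau\|Q_ku\|^2_{L^2(w_k)}-2\ave{a_k,u}_{L^2(w_k)} .
\]
This is a strictly convex function of $u$, with Euler equation $u-\tau P_kQ_ku=a_k$. Therefore $e_k=\calE_k(u_k,Q_ku_k)$, and in particular $|e_k|\lesssim A$. By Pythagoras' theorem,
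\begin{equation}\label{eq:gain}
\calE_k(u_k,Q_k^+u_k)=e_k-\tau\|(Q_k^+-Q_k)u_k\|^2_{L^2(w_k)} .
\end{equation}

The pair $(u_k,Q_k^+u_k)$ is admissible at level $k+1$, and both entries are bounded by $2$. Hence
\begin{equation}\label{eq:step}
e_{k+1}\le\calE_k(u_k,Q^+_ku_k)+C\int|w_{k+1}-w_k|-2\int w_ku_k(a_{k+1}-a_k).
\end{equation}
In the last integral we may replace $w_k$ by $E^1_{k+1}w_k=\Delta^1_kw_k+E^1_kw_k$. By \eqref{eq:ab}, its absolute value is at most
\[
2\int|\Delta^1_kw_k|\,b_k+2\int b_k^2E^1_kw_k\lesssim\int\frac{|\Delta^1_kw_k|^2}{E^1_kw_k}+\int w_kb_k^2 .
\]
Insert \eqref{eq:gain} into \eqref{eq:step}, sum over $k$ and use Lemma \ref{lem:ent}. We get
\begin{equation}\label{eq:sumgain}
\tau\sum_k\|(Q_k^+-Q_k)u_k\|^2_{L^2(w_k)}\lesssim\Lambda A .
\end{equation}

Finally, we have the identity
\[
\Delta^2_k(w_ku_k)=E^2_{k+1}w_k\cdot(Q_k^+-Q_k)u_k+Q_ku_k\cdot\Delta^2_kw_k .
\]
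By \eqref{eq:reg}, the first term contributes at most $C\sum_k\|(Q_k^+-Q_k)u_k\|^2_{L^2(w_k)}$ to $\|u\|_*^2$, and we apply \eqref{eq:sumgain}. The second term is handled by $|Q_ku_k|\le2$ and Lemma \ref{lem:ent}.
\end{proof}

\subsection{The remainder}
The next lemma is a weighted variant of the box norm telescoping in \cite{Kov}. It loses a large power of $\delta$, but it requires no relation between different $z_k$.

\begin{lem}\label{lem:box}
If $z_k$ is $\Sigma^2_k$-measurable and $|z_k|\le1$ for all $k$, then $\|(P_kz_k)_k\|_*^2\lesssim\delta^{-8}A$.
\end{lem}

\begin{proof}
On $[0,4]\times[\delta,2]^2$ consider
\[
h(t,s,s')=\frac{t^2}{ss'}+C_0\delta^{-6}(s^2+s'^2).
\]
For the first summand, the second derivative in $t$ is at least $1/2$. Its mixed derivatives involving $t$ are $O(\delta^{-3})$, and its other second derivatives are $O(\delta^{-4})$. So $h$ is convex if the absolute constant $C_0$ is large. Also $0\le h\lesssim\delta^{-6}$ and $|\nabla h|\lesssim\delta^{-6}$.

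For $\delta\le w\le2$ write $w^y=w(\cdot,y)$, and define
\[
\Phi_{k,l}(w)=\sum_{I,J}\frac{|I|}{|J|}\int_J\int_Jh\big(\ave{w^yw^{y'}}_I,\ave{w^y}_I,\ave{w^{y'}}_I\big)\ud y\ud y',
\]
where $I$ and $J$ run over the atoms of $\calI_k$ and $\calJ_l$. The bounds on $h$ and Jensen's inequality give
\begin{equation}\label{eq:Phi}
0\le\Phi_{k,l}(w)\le\Phi_{k+1,l}(w)\lesssim\delta^{-6},\qquad|\Phi_{k,l}(w)-\Phi_{k,l}(\tilde w)|\lesssim\delta^{-6}\|w-\tilde w\|_1 .
\end{equation}

For $x,x'$ in an atom $I$ of $\calI_k$, put $\kappa_{x,x'}(y)=w(x,y)w(x',y)/\ave{w^y}_I$. By Fubini's theorem,
\[
\Phi_{k,l}(w)=\sum_I\frac1{|I|}\int_I\int_I\|E^2_l\kappa_{x,x'}\|^2_{L^2(Y)}\ud x\ud x'+2C_0\delta^{-6}\int(E^1_kw)^2 .
\]
Take $w=w_k$. Since $z_k(x',\cdot)$ is constant on the atoms of $\calJ_k$, for $x\in I$ we have
\[
\Delta^2_k(w_kP_kz_k)(x,y)=\frac1{|I|}\int_Iz_k(x',y)\,\Delta^2_k\kappa_{x,x'}(y)\ud x' .
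\]
The Cauchy--Schwarz inequality, orthogonality and \eqref{eq:Phi} now yield
\begin{align*}
\int|\Delta^2_k(w_kP_kz_k)|^2&\le\Phi_{k,k+1}(w_k)-\Phi_{k,k}(w_k)\\
&\le\Phi_{k+1,k+1}(w_{k+1})-\Phi_{k,k}(w_k)+C\delta^{-6}\|w_{k+1}-w_k\|_1 .
\end{align*}
The sum over $k$ is $\lesssim\delta^{-6}(1+A)\lesssim\delta^{-7}A$. It remains to use $E^2_kw_k\ge\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix an integer $\ell\ge1$ and put $\tau=\delta^{4/\ell}/(2\ell)$. We use the partial fraction identity
\[
\sum_{j=0}^\ell(-1)^j\binom\ell j\frac1{1-jx}=\ell!\,(-x)^\ell\prod_{j=1}^\ell\frac1{1-jx}
\]
with $x=\tau P_kQ_k$, acting on $L^\infty$. Applied to $a_k$, it gives
\[
a_k=\sum_{j=1}^\ell(-1)^{j+1}\binom\ell ju^{j\tau}_k+\ell!\,(-\tau)^\ell P_kz_k,
\]
where
\[
z_k=Q_k(P_kQ_k)^{\ell-1}\prod_{j=1}^\ell(1-j\tau P_kQ_k)^{-1}a_k .
\]
This function is $\Sigma^2_k$-measurable and bounded by $2^\ell$. By Lemmas \ref{lem:res} and \ref{lem:box},
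\[
\|a\|_*\lesssim_\ell\big(\tau^{-1/2}\Lambda^{1/2}+\tau^\ell\delta^{-4}\big)A^{1/2}\lesssim_\ell\delta^{-2/\ell}\Lambda^{1/2}A^{1/2}.
\]
Choose $\ell>2/\eps$.
\end{proof}

\section{Twisted martingale paraproducts}
\subsection{Testing on bounded functions}
\begin{prop}\label{prop:test}
For a dyadic pair, $\rho>1$ and $1\le u<\infty$ we have
\[
\|V^\rho(\Pi(F,G))\|_u\lesssim_{\rho,u}\|F\|_\infty\|G\|_\infty .
\]
\end{prop}

\begin{proof}
Let $F,G$ be real and bounded by $1$, and write $\Pi=\Pi(F,G)$. Define pointwise
\[
\alpha_{s,t}=\max_{s\le k\le t}|F_k-F_s|+\Big(\sum_{s\le k<t}|\Delta^1_kF|^2\Big)^{1/2},
\]
and define $\beta_{s,t}$ in the same way using $G_k$ and $\Delta^2_kG$. For $\eta,\gamma>0$ put
\[
Z_{\eta,\gamma}=\max\{|\Pi_{s,t}|\colon\alpha_{s,t}\le\eta,\ \beta_{s,t}\le\gamma\},\qquad\zeta=\min(1,\eta,\gamma).
\]
Here and below, the maximum of the empty set is zero. We first show that for $0<\eps<1/2$
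\begin{equation}\label{eq:Z}
\|Z_{\eta,\gamma}\|_{1/(2\eps)}\lesssim_\eps\eta\gamma\,\zeta^{-4\eps}.
\end{equation}

For $c\in\eta\Z\cap[-1,1]$, let $Z^c$ be the same maximum with the extra condition $|F_s-c|\le\eta$. There are $O(\zeta^{-1})$ values of $c$, and $Z_{\eta,\gamma}=\max_cZ^c$. We claim that
\begin{equation}\label{eq:Zc}
\int_\Omega Z^c\lesssim_\eps\eta\gamma\,\zeta^{-2\eps}|\Omega|^{1-\eps}
\end{equation}
for every measurable set $\Omega$. This bounds $Z^c$ in $L^{1/\eps,\infty}$, and hence in $L^{1/(2\eps)}$. Taking the maximum over $c$ costs a further factor $\zeta^{-2\eps}$, so \eqref{eq:Zc} implies \eqref{eq:Z}.

To prove \eqref{eq:Zc}, we may assume that $|\Omega|>0$ and that $Z^c>0$ on $\Omega$. Choose measurable $s=s(x,y)$ and $t=t(x,y)$ that attain the maximum on $\Omega$. After splitting $\Omega$ in two, we may assume that $\Pi_{s,t}$ has constant sign there. Put
\[
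\Omega_k=\{(x,y)\in\Omega\colon s\le k<t\},\qquad\delta=\zeta^2|\Omega|,\qquad w_k=\delta+1_{\Omega_k}.
\]
Fix a real $\chi\in C_c^\infty(\R)$ with $|\chi|\le1$ and $\chi(x)=x/4$ for $|x|\le2$. Let $a_k=\chi((F_k-c)/\eta)$. On $\Omega_k$ we have $F_k-c=4\eta a_k$. Therefore, on $\Omega$,
\begin{equation}\label{eq:lin}
\Pi_{s,t}=4\eta\sum_k(w_k-\delta)a_k\Delta^2_kG+(c-F_s)(G_t-G_s).
\end{equation}
The last term is at most $\eta\gamma$ in absolute value. The sum vanishes outside $\Omega$.

By Taylor's formula and \eqref{eq:reg}, the conditions \eqref{eq:ab} hold with $b_k=C|\Delta^1_kF|/\eta$. We have $\sum_k|w_{k+1}-w_k|\le2\cdot1_\Omega$. Since $\|F\|_2,\|G\|_2\le1$, we also have
\[
\sum_k\int w_k|\Delta^1_kF|^2\le\delta+\eta^2|\Omega|\le2\eta^2|\Omega|,\qquad\sum_k\int w_k|\Delta^2_kG|^2\le2\gamma^2|\Omega| .
\]
Thus $A\lesssim|\Omega|$. The Cauchy--Schwarz inequality, \eqref{eq:reg} and Proposition \ref{prop:key} give
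\begin{align*}
\Big|\sum_k\int w_ka_k\Delta^2_kG\Big|&=\Big|\sum_k\int\Delta^2_k(w_ka_k)\Delta^2_kG\Big|\\
&\le\|a\|_*\Big(\sum_k\int w_k|\Delta^2_kG|^2\Big)^{1/2}\lesssim_\eps\delta^{-\eps}\gamma|\Omega| .
\end{align*}
The same argument gives the same bound for the constant weights $\delta$ in place of $w_k$. Integrating \eqref{eq:lin} over $\Omega$ proves \eqref{eq:Zc}.

Now choose $\kappa>0$ so small that $\varrho=2\rho(1-\kappa)>2$, and let $\theta(x)=\max(x^{1-\kappa},x^{1+\kappa})$. Apply \eqref{eq:Z} with $\eps\le\min(\kappa/8,1/(4u))$. Summing geometric series, we see that
\[
Z=\sum_{\eta,\gamma\in2^\Z}\frac{Z_{\eta,\gamma}}{\theta(\eta)\theta(\gamma)}
\]
satisfies $\|Z\|_{2u}\lesssim1$. For all $s<t$ we have
\[
|\Pi_{s,t}|\lesssim Z\,\theta(\alpha_{s,t})\,\theta(\beta_{s,t}),
\]
since $\Pi_{s,t}=0$ when $\alpha_{s,t}\beta_{s,t}=0$. By the Cauchy--Schwarz inequality,
\[
V^\rho(\Pi)\lesssim Z\,V^{2\rho}(\theta(\alpha))\,V^{2\rho}(\theta(\beta))\lesssim Z\,\theta(V^\varrho(\alpha))\,\theta(V^\varrho(\beta)).
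\]
Finally, $V^\varrho(\alpha)\le V^\varrho(F_k)+\|\Delta^1_kF\|_{\ell^2_k}$ has bounded moments of every order by \eqref{eq:DBL}. The same holds for $V^\varrho(\beta)$, and H\"older's inequality finishes the proof.
\end{proof}

\subsection{Stopping cells}
\begin{proof}[Proof of Theorem \ref{thm:mart}]
By Lemma \ref{lem:red} we work with a dyadic pair. Since $r<\min(p,q)$, we can fix exponents
\[
\max(r,1)<\sigma<\nu<\min(p,q).
\]
Put $F^*_k=\max_{l\le k}E^1_l|F|$ and $G^*_k=\max_{l\le k}E^2_l|G|$, and let $f=F_N^*$, $g=G_N^*$.

We build a collection $\calS$ of cells, starting from the cell of level $0$. The children of $S\in\calS$ are the maximal cells $Q\subset S$, taken at their earliest level, such that
\[
\ave{f^\nu}_Q>4\ave{f^\nu}_S\qquad\text{or}\qquad\ave{g^\nu}_Q>4\ave{g^\nu}_S .
\]
Let $E(S)$ be the part of $S$ not covered by its children. These sets are pairwise disjoint, and $|E(S)|\ge|S|/2$.

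Let $k_S$ be the level of $S$. At a point of $S$, let $\tau_S$ be the level of the child containing it, or $N$ if there is none. At every point, the intervals $[k_S,\tau_S]$ of the stopping cells containing it are consecutive and cover $[0,N]$. Define
\[
h_S=1_S\big(V^\rho(\Pi;[k_S,\tau_S])+4F^*_{\tau_S}G^*_{\tau_S}\big).
\]
Writing $[s_S,t_S]=[s,t]\cap[k_S,\tau_S]$ and summing over the nondegenerate intersections, we have
\[
\Pi_{s,t}=\sum_S\big(\Pi_{s_S,t_S}+(F_{s_S}-F_s)(G_{t_S}-G_{s_S})\big).
\]
The second term vanishes unless $s<k_S<t$. For a given $S$ this happens for at most one interval of a partition. Hence
\begin{equation}\label{eq:sparse}
V^\rho(\Pi)\le\sum_{S\in\calS}h_S .
\end{equation}

We claim that
\begin{equation}\label{eq:tree}
\ave{h_S^\sigma}_S^{1/\sigma}\lesssim\ave{f^\nu}_S^{1/\nu}\ave{g^\nu}_S^{1/\nu}.
\end{equation}
If an average on the right vanishes, then so does $h_S$. Otherwise we normalize both averages to be $1$. The cell $S$ is partitioned by its children and by the cells of level $N$ inside $E(S)$. On each cell $Q$ of this partition, $\ave{f^\nu}_Q$ and $\ave{g^\nu}_Q$ are at most $16$. Moreover, on $Q$ the function $F^*_{\tau_S}\le f$ depends only on $y$, while $G^*_{\tau_S}\le g$ depends only on $x$. So the average of their product over $Q$ factors, and we obtain
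\begin{equation}\label{eq:indep}
\big\langle(1+F^*_{\tau_S})^\nu(1+G^*_{\tau_S})^\nu\big\rangle_S\lesssim1 .
\end{equation}
This takes care of the second term of $h_S$.

For integers $i,j\ge0$, let $\Omega_{ij}\subset S$ be the set where
\[
2^i\le1+F^*_{\tau_S}<2^{i+1}\qquad\text{and}\qquad2^j\le1+G^*_{\tau_S}<2^{j+1}.
\]
By \eqref{eq:indep}, $|\Omega_{ij}|\lesssim2^{-(i+j)\nu}|S|$. On $S$, let $\vartheta$ be the first $k\ge k_S$ with $E^1_k|F|>2^{i+1}$, or $N$ if there is none. This is a stopping time for $(\Sigma_k^1)$. Put
\[
F^{(i)}=F_\vartheta\,1_{\{E^1_{k_S}|F|\le2^{i+1}\}} .
\]
Then $|F^{(i)}|\le2^{i+2}$ by \eqref{eq:reg}. By optional stopping, $E^1_kF^{(i)}=F_k$ on $\Omega_{ij}$ for $k_S\le k\le\tau_S$. Define $G^{(j)}$ in the same way. Apply Proposition \ref{prop:test} to $F^{(i)}$ and $G^{(j)}$ on the cell $S$. H\"older's inequality gives
\[
\int_{\Omega_{ij}}V^\rho(\Pi;[k_S,\tau_S])^\sigma\lesssim2^{(i+j)\sigma}|\Omega_{ij}|^{1-\sigma/u}|S|^{\sigma/u}\lesssim2^{(i+j)(\sigma-\nu+\sigma\nu/u)}|S| .
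\]
For large $u$ this is summable in $i$ and $j$, which proves \eqref{eq:tree}.

Let $M_\nu f=\sup_Q\ave{|f|^\nu}_Q^{1/\nu}1_Q$, the supremum being over all cells. If $r\le1$, then \eqref{eq:sparse} and \eqref{eq:tree} give
\[
\|V^\rho(\Pi)\|_r^r\le\sum_S|S|\ave{h_S^\sigma}_S^{r/\sigma}\lesssim\sum_S\int_{E(S)}(M_\nu f\,M_\nu g)^r\le\|M_\nu f\|_p^r\|M_\nu g\|_q^r .
\]
If $r>1$, then for $H\ge0$ they give
\[
\int V^\rho(\Pi)H\le\sum_S|S|\ave{h_S^\sigma}_S^{1/\sigma}\ave{H^{\sigma'}}_S^{1/\sigma'}\lesssim\int M_\nu f\,M_\nu g\,M_{\sigma'}H .
\]
We have $\nu<\min(p,q)$, and in the second case $\sigma'<r'$. In both cases the inequalities of H\"older and Doob complete the proof.
\end{proof}

\subsection{Higher degrees of linearity}
Let $X_1,\dots,X_n$ be filtered probability spaces. On their product, let $E^j_k$ be the $k$th conditional expectation in the $j$th variable.

\begin{prop}\label{prop:multi}
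Let $\varrho>2$, let the exponents be as in Theorem \ref{thm:main}, and put
\[
W_{s,t}=\sum_{s\le k<t}(E^1_{k+1}f_1-E^1_kf_1)\prod_{j=2}^nE^j_kf_j .
\]
Then $\|V^\varrho(W)\|_r\lesssim\prod_j\|f_j\|_{p_j}$.
\end{prop}

\begin{proof}
We may assume $\varrho<3$. Put $G_k=E^1_kf_1$, and for $j\ge2$ put
\[
F^j_k=E^j_kf_j,\qquad A_j=\sup_k|F^j_k|+V^\varrho(F^j_k),\qquad\Pi^j_{s,t}=\sum_{s\le k<t}(F^j_k-F^j_s)(G_{k+1}-G_k).
\]
In the rest of the proof $i$ and $j$ range over $2,\dots,n$. We show that pointwise
\begin{equation}\label{eq:sew}
V^\varrho(W)\lesssim V^\varrho(G_k)\prod_jA_j+\sum_jV^{\varrho/2}(\Pi^j)\prod_{i\ne j}A_i .
\end{equation}
The proposition then follows from H\"older's inequality, \eqref{eq:DBL}, and Theorem \ref{thm:mart} in the variables $(x_j,x_1)$ with the other variables frozen.

Fix a point. If the right side of \eqref{eq:sew} vanishes, then so does $W$. Otherwise, by homogeneity, we may assume that each $A_j$ and the right side equal $1$. The function
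\[
\omega(s,t)=V^\varrho(G_k;[s,t])^\varrho+\sum_jV^\varrho(F^j_k;[s,t])^\varrho+\sum_jV^{\varrho/2}(\Pi^j;[s,t])^{\varrho/2}
\]
is superadditive, and $\omega\lesssim1$. Let $R_k=\prod_jF^j_k$ and $R^j_k=\prod_{i\ne j}F^i_k$. Define
\[
\Xi_{s,t}=R_s(G_t-G_s)+\sum_jR^j_s\,\Pi^j_{s,t}.
\]
Then $W_{s,t}=\sum_{s\le k<t}\Xi_{k,k+1}$. For $s<l<t$ we have $\Pi^j_{s,t}=\Pi^j_{s,l}+\Pi^j_{l,t}+(F^j_l-F^j_s)(G_t-G_l)$. Consequently,
\begin{align*}
\Xi_{s,l}+\Xi_{l,t}-\Xi_{s,t}&=\Big(R_l-R_s-\sum_jR^j_s(F^j_l-F^j_s)\Big)(G_t-G_l)\\
&\qquad+\sum_j(R^j_l-R^j_s)\Pi^j_{l,t}.
\end{align*}
By Taylor's formula this is $O(\omega(s,t)^{3/\varrho})$.

A partition $(k_h)$ of $[s,t]$ into $L\ge2$ intervals has an interior point with $\omega(k_{h-1},k_{h+1})\le2\omega(s,t)/(L-1)$. Start from the partition into unit intervals and remove such points one at a time. Since $3/\varrho>1$, we get
\[
|W_{s,t}-\Xi_{s,t}|\lesssim\sum_{L\ge2}\Big(\frac{\omega(s,t)}{L-1}\Big)^{3/\varrho}\lesssim\omega(s,t)^{3/\varrho}.
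\]
Hence $|W_{s,t}|\lesssim\omega(s,t)^{1/\varrho}$, and \eqref{eq:sew} follows from superadditivity.
\end{proof}

\section{Twisted singular integrals}
\begin{proof}[Proof of Theorem \ref{thm:var}]
We restrict $k$ to a finite interval. Let $\ell_j(k)=\lfloor\lambda_jk\rfloor$, which is strictly increasing in $k$. Dilating each variable of $K_k$ by a factor between $1/2$ and $2$ preserves the hypotheses. So we may replace $2^{-\lambda_jk}$ by $2^{-\ell_j(k)}$. For a function $\psi$ on $\R^{d_j}$, write $\psi_kf$ for the convolution of $f$ with $\psi_{[\ell_j(k)]}$ in the variable $x_j$. Let $E^j_k$ be the operator $\E_{\ell_j(k)}$ acting in $x_j$.

\smallskip
\emph{Step I: tensor products.} Expand $K_k$ in Hermite functions:
\[
K_k=\sum_\mu c_{k,\mu}\,h_{\mu_1}\otimes\dots\otimes h_{\mu_n}.
\]
The numbers $\sup_k|c_{k,\mu}|$ decay faster than any power of $|\mu|$. Each Schwartz seminorm of $h_{\mu_j}$ grows at most polynomially. Fix $\varphi^j\in C_c^\infty(\R^{d_j})$ with integral one. Write $h_{\mu_j}$ as $(\int h_{\mu_j})\varphi^j$ plus a function with integral zero, and multiply out. The total coefficient of $\varphi^1\otimes\dots\otimes\varphi^n$ is $\int K_k=0$.

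Since $\|\cdot\|_r^{\min(r,1)}$ is subadditive, it now suffices to treat kernels $K_k=c_k\psi^1\otimes\dots\otimes\psi^n$ with $|c_k|\le1$. Here each $\psi^j$ either equals $\varphi^j$ or has integral zero, and at least one has integral zero. We need a bound that is polynomial in finitely many Schwartz seminorms of the $\psi^j$. All the bounds below are of this form.

If two factors have integral zero, then $V^1(T)$ is dominated by the product of two square functions and $n-2$ fiberwise maximal functions. We conclude by \eqref{eq:LP} and H\"older's inequality. By symmetry, the remaining case is
\[
T_{s,t}=\sum_{s\le k<t}c_k\psi_kf_1\prod_{j=2}^n\varphi^j_kf_j,\qquad\int\psi=0 .
\]

\emph{Step II: the non-cancellative factors.} Let $R_k=\prod_{j\ge2}E^j_kf_j$ and $1/q=\sum_{j\ge2}1/p_j$. Change one factor at a time, and use \eqref{eq:JSW}, \eqref{eq:DBL} and the maximal theorem. This shows that each of the functions
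\begin{equation}\label{eq:three}
\Big\|\prod_{j\ge2}\varphi^j_kf_j-R_k\Big\|_{\ell^2_k},\qquad\|R_{k+1}-R_k\|_{\ell^2_k},\qquad\sup_k|R_k|
\end{equation}
has $L^q$ quasi-norm $\lesssim\prod_{j\ge2}\|f_j\|_{p_j}$. By the first of these bounds and \eqref{eq:LP}, we may replace $\prod_{j\ge2}\varphi^j_kf_j$ by $R_k$. The error is controlled even in $V^1$.

\smallskip
\emph{Step III: the cancellative factor.} Let $G=\sum_lc_l\psi_lf_1$. By \eqref{eq:LP}, $\|G\|_{p_1}\lesssim\|f_1\|_{p_1}$. Put $e_k=\sum_{l<k}c_l\psi_lf_1-E^1_kG$. With $\varphi=\varphi^1$ we have
\[
e_k=(\varphi_kG-E^1_kG)+\sum_{l<k}c_l(1-\varphi_k)\psi_lf_1-\sum_{l\ge k}c_l\varphi_k\psi_lf_1 .
\]
For $b\ge0$, the functions $\psi-\varphi_{[b]}*\psi$ and $\varphi*\psi_{[b]}$ have integral zero, and their Schwartz seminorms are $O(2^{-b})$. Apply \eqref{eq:LP} for each fixed value of $k-l$, with $b=|\ell_1(k)-\ell_1(l)|\ge|k-l|$. Together with \eqref{eq:JSW} this gives
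\begin{equation}\label{eq:ek}
\big\|\|e_k\|_{\ell^2_k}\big\|_{p_1}\lesssim\|f_1\|_{p_1}.
\end{equation}
Now $c_k\psi_kf_1=(E^1_{k+1}G-E^1_kG)+(e_{k+1}-e_k)$. Summation by parts yields
\begin{align*}
\sum_{s\le k<t}R_k\,c_k\psi_kf_1&=\sum_{s\le k<t}R_k(E^1_{k+1}G-E^1_kG)\\
&\qquad+R_te_t-R_se_s-\sum_{s\le k<t}(R_{k+1}-R_k)e_{k+1}.
\end{align*}
The $2$-variation of the second line is at most
\[
\big(2\sup_k|R_k|+\|R_{k+1}-R_k\|_{\ell^2_k}\big)\|e_k\|_{\ell^2_k},
\]
which is controlled by \eqref{eq:three} and \eqref{eq:ek}. For the first line, apply Proposition \ref{prop:multi} on each product of dyadic cubes of the coarsest scale. Then sum the $r$th powers over these products by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Theta\in C_c^\infty(\R^d)$ equal $1$ near the origin, and define
\[
\widehat K_k=(m\circ D_{2^k})(\Theta-\Theta\circ D_2).
\]
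These kernels satisfy the assumptions of Theorem \ref{thm:var}. For Schwartz functions $f_j$, dominated convergence gives $T_{-N,N}\to T_m(f_1,\dots,f_n)$ pointwise. Hence $|T_m(f_1,\dots,f_n)|\le V^3(T)$.
\end{proof}

\begin{rem}\label{rem:sharp}
Suppose that the estimate of Theorem \ref{thm:main} holds for all symbols, with some $p_j\in[1,\infty]$. Test it on $f_j(x)=g_j(x_1)\Psi(\eps x_2,\dots,\eps x_n)$, where $g_j$ and $\Psi\ne0$ are Schwartz functions. Rescale $x_2,\dots,x_n$ and let $\eps\to0$. Fatou's lemma gives
\[
\|(Bg_1)g_2\cdots g_n\|_{L^r(\R^{d_1})}\lesssim\prod_j\|g_j\|_{L^{p_j}(\R^{d_1})},
\]
where $B$ is the linear Fourier multiplier with symbol $m(\cdot,0,\dots,0)$. By the converse of H\"older's inequality, $\|Bg_1\|_{p_1}\lesssim\|g_1\|_{p_1}$. We can arrange that $B$ is a Riesz transform: multiply the Riesz symbol in $\xi_1$ by a smooth $D_t$-invariant cutoff that vanishes near $\{\xi_1=0\}$ and equals $1$ when $\xi_2=\dots=\xi_n=0$. Thus $1<p_1<\infty$, and likewise for the other exponents.
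\end{rem}

\section{Ergodic paraproducts}\label{sec:erg}
\subsection{Ergodic--martingale paraproducts}
Let $U$ be a measure preserving transformation of a probability space $\Omega$, and let $\calG_0\supset\calG_1\supset\cdots$ be sub-$\sigma$-algebras. As in \cite{KSt}, assume that
\[
\E(g\circ U|\calG_k)=\E(g|\calG_k)\circ U,\qquad g\in L^1(\Omega),\ k\ge0 .
\]
Write $A_Nf=N^{-1}\sum_{i=0}^{N-1}f\circ U^i$. Fix $c>1$ and let $N_k=\lfloor c^k\rfloor$.

\begin{cor}
Let $1<p,q<\infty$, $1/r=1/p+1/q$ and $\varrho>2$. For $f\in L^p$ and $g\in L^q$, the $\varrho$-variation of the partial sums of
\[
\sum_{k\ge0}A_{N_k}f\cdot\big(\E(g|\calG_{k+1})-\E(g|\calG_k)\big)
\]
has $L^r$ quasi-norm $\lesssim\|f\|_p\|g\|_q$. In particular, the series converges almost everywhere.
\end{cor}

\begin{proof}
We use the following estimate from \cite{JKRW,JRW}. For $\phi\colon\Z\to\mathbb C$, let $A_N\phi(x)$ be the average of $\phi$ over $\{x,\dots,x+N-1\}$, and let $\phi^{(l)}$ be its average over dyadic blocks of length $2^l$. Then
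\begin{equation}\label{eq:JRW}
\Big\|\Big(\sum_{l\ge0}\max_{2^l\le N<2^{l+1}}|A_N\phi-\phi^{(l)}|^2\Big)^{1/2}\Big\|_{\ell^p}\lesssim\|\phi\|_{\ell^p},\qquad1<p<\infty .
\end{equation}

Restrict the series to $k<k_0$, and fix a power of two $L\ge N_{k_0}$. Give $X=\{0,\dots,2L-1\}$ the uniform probability measure. On $X\times\Omega$ put $F(x,\omega)=f(U^x\omega)$ and $G(x,\omega)=g(U^x\omega)$. Define $l_k$ by $2^{l_k}\le N_k<2^{l_k+1}$. Each value of $l_k$ occurs $O_c(1)$ times. Let $F_k$ be the average of $F$ in $x$ over dyadic blocks of length $2^{l_k}$, and let
\[
G_k(x,\cdot)=\E(G(x,\cdot)|\calG_k)=\E(g|\calG_k)\circ U^x .
\]

On $\{x<L\}$ write $(A_{N_k}f)(U^x\omega)=F_{k+1}+e_k$. By \eqref{eq:JRW} and \eqref{eq:DBL}, the $L^p$ norm of $\|e_k\|_{\ell^2_k}$ on this set is $\lesssim\|f\|_p$. So $\sum_k|e_k||G_{k+1}-G_k|$ satisfies the required $L^r$ bound. After reversing time, $-\sum_kF_{k+1}(G_{k+1}-G_k)$ is the sum of Proposition \ref{prop:multi} with $n=2$. This proves the estimate on $\{x<L\}\times\Omega$. Each slice $\{x\}\times\Omega$ of this set gives the same contribution, because $U$ preserves measure. Finally, let $k_0\to\infty$.
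\end{proof}

\subsection{Commuting flows}
Let $U_1,\dots,U_n$ be commuting, jointly measurable, measure preserving actions of $\R^{d_1},\dots,\R^{d_n}$ on a $\sigma$-finite measure space $\Omega$.

\begin{cor}
Let the kernels and exponents be as in Theorem \ref{thm:var}, and suppose that every $K_k$ is supported in the unit ball. For $f_j\in L^{p_j}(\Omega)$, the $\varrho$-variation of the partial sums of
\[
\sum_{k\in\Z}\int_{\R^d}K_k(z)\prod_{j=1}^nf_j\big(U_j(-2^{-\lambda_jk}z_j)\omega\big)\ud z
\]
has $L^r(\Omega)$ quasi-norm $\lesssim\prod_j\|f_j\|_{p_j}$. In particular, the series converges almost everywhere.
\end{cor}

\begin{proof}
We use Calder\'on's transference. Restrict to $|k|\le N$ and take $L\ge\max_j2^{\lambda_jN}$. For fixed $\omega$, apply Theorem \ref{thm:var} to the functions
\[
x\mapsto f_j(U_1(x_1)\cdots U_n(x_n)\omega)\,1_{[-2L,2L]^d}(x).
\]
For $x\in[-L,L]^d$ the resulting sums are those of the corollary at the point $U_1(x_1)\cdots U_n(x_n)\omega$. Raise the estimate to the power $r$, integrate in $\omega$ and use H\"older's inequality. The powers of $L$ cancel, and we let $N\to\infty$.
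\end{proof}

\end{document}
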